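\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\P{\mathbb P}\def\E{\mathbb E}
\def\e{\varepsilon}
\def\Per{\operatorname{Per}}\def\div{\operatorname{div}}
\def\osc{\operatorname*{osc}}\def\Vol{\textup{Vol}}
\def\one{\mathbf 1}\def\A{\mathbf A}
\def\N{\mathcal N}\def\G{\mathcal G}\def\D{\mathcal D}
\def\bb{\overline\beta}
\newcommand{\step}[1]{\medskip\noindent{\bf $\circ$ #1}}

\begin{document}
\title{The Roughness of the Contact Line on a Random Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
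We study volume constrained minimizers of the capillary energy in three dimensions when the solid carries random roughness and random chemical texture at a small scale $\e$. In the Wenzel regime we prove that an arc of the contact line of length $\ell$ deviates from a circle by $\e^{2/3}\ell^{1/3}$, with upper and lower bounds that match up to logarithms. This confirms the roughness exponent $1/3$ predicted in the physics literature, and shows that $2/3$ is the optimal exponent in the rate of convergence to a spherical cap. We also show that the homogenized contact angle appears outside of a boundary layer of thickness $\e|\log\e|^{1/2}$.
\end{abstract}
\maketitle

\section{Introduction}

A drop of liquid $L\subset\R^3$ rests on a solid $S_\e=\e S$, which looks like a half-space from far away and is disordered at the scale $\e$. We write $X=(x,z)\in\R^2\times\R$. Up to additive and multiplicative constants, the interfacial energy of the drop is
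\begin{equation}\label{eqn: energy}
E_\e(L)=\mathcal H^2(\partial L\setminus S_\e)+\int_{\partial L\cap\partial S_\e}\cos\theta_Y(X/\e)\,d\mathcal H^2,
\qquad \cos\theta_Y=\frac{\sigma_{\rm SL}-\sigma_{\rm SV}}{\sigma_{\rm LV}}\in[-1,1].
\end{equation}
The sign convention is that of Feldman and Kim \cite{FK}, so $\cos\theta_Y>0$ where the solid is hydrophobic. As $\e\to0$ the minimizers with a given volume approach a spherical cap. Two quantitative questions were raised in \cite{FK} for periodic solids: how close is the drop to the cap, and how far from the solid must one go to see the homogenized contact angle? This paper answers both, up to logarithms, for a class of random solids.

For a random solid there is a prediction going back to the 1980s. Displacing an arc of the contact line of length $\ell$ by an amount $h$ costs surface energy of order $h^2$. The arc sweeps over $\ell h/\e^2$ independent cells of the solid, so it can gain wetting energy of order $\e\sqrt{\ell h}$. These balance when
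\begin{equation}\label{eqn: prediction}
h\sim\e^{2/3}\ell^{1/3}.
\end{equation}
The power $1/3$ is called the \emph{roughness exponent}. This reasoning ignores the energy stored in the microscopic wiggles of the contact line. That energy is of order $\e\ell$, it depends on the position and direction of the line in an unknown way, and for $\ell\gg\e$ it is much larger than both terms which were balanced. It is the main obstacle to a proof of \eqref{eqn: prediction}.

\medskip

We now describe the solid. Let $(\omega_k)_{k\in\Z^2}$ be independent and identically distributed, and let $\Box_k=k+[0,1)^2$. The following are assumed for every value of $\omega$.
\begin{enumerate}[(A1)]
\item The complement of $S$ is $\Theta(\{z>0\})$, where $\Theta$ is $M$-bi-Lipschitz on $\{z\ge0\}$ and is the identity on $\{z\ge1\}$. Over $\Box_k$, the maps $\Theta-\mathrm{id}$ and $\cos\theta_Y\circ\Theta$ are the translates by $k$ of fixed measurable functions of $(\omega_{k+j})_{|j|_\infty\le1}$.
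\item There is $\kappa>0$ such that every bounded set of finite perimeter $F\subset\R^3\setminus S$ satisfies
\[\Big|\int_{\partial F\cap\partial S}\cos\theta_Y\,d\mathcal H^2\Big|\le(1-\kappa)\,\mathcal H^2(\partial F\setminus S).\]
\end{enumerate}
Assumption (A1) allows pillars with vertical walls. It also allows subgraphs $S=\{z\le\phi(x)\}$ of bounded Lipschitz functions $\phi\le0$, for which $\Theta(x,z)=(x,z+\phi(x)(1-z)_+)$. Assumption (A2) is the strict form of the \emph{Wenzel regime}: it never pays to trap a pocket of one fluid between the solid and the other fluid. It holds for any solid as in (A1) when $\sup|\cos\theta_Y|$ is small. For a subgraph it holds when $|\cos\theta_Y|\sqrt{1+|D\phi|^2}\le1-\kappa$, so it covers all flat chemically textured solids with $\sup|\cos\theta_Y|<1$.

The wetting energy per unit of projected area, and the homogenized contact angle, are given by
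\[\beta(x)=\big(\cos\theta_Y\circ\Theta\;\,|\partial_1\Theta\times\partial_2\Theta|\big)(x,0),\qquad
\beta_k=\int_{\Box_k}\beta\,dx,\qquad \cos\overline\theta_Y=\bb:=\E\beta_0 .\]
Applying (A2) to $\Theta([0,r]^2\times(0,1))$ with $r\to\infty$ gives $|\bb|\le1-\kappa$. For the lower bounds we need the disorder to be nondegenerate:
\begin{enumerate}[(A1)]\setcounter{enumi}{2}
\item $\varsigma^2:=\sum_{k\in\Z^2}\operatorname{Cov}(\beta_0,\beta_k)>0$.
\end{enumerate}
This holds whenever the $\beta_k$ are independent and not constant, as for a random checkerboard.

On an infinite random solid there need not be a best place for the drop, and the walls of a container would exert forces of their own. We therefore use periodic lateral conditions. The variables $\omega_k$ are indexed by $(\Z/N\Z)^2$, and $x$ ranges over a large torus of side $\e N$. We normalize the volume so that the limiting cap is $L_0=B_1(0,\bb)\cap\{z>0\}$, and we call $\Sigma_0$ the spherical part of its boundary. For a minimizer $L_\e$ of \eqref{eqn: energy} with $|L_\e|=|L_0|$, let $\Sigma_\e$ be the closure of the liquid-vapor interface. The \emph{contact line} $\Gamma_\e$ is the projection of $\Sigma_\e\cap\partial S_\e$ to the $x$ variable.

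\begin{mainthm}[see Theorem~\ref{thm: regular}]\label{thm: upper}
Assume \textup{(A1)} and \textup{(A2)}, and let $p\ge1$. There is $C$ such that, if $\e\le1/C$ and $C\le\e N\le\e^{-p}$, the following holds with probability at least $1-\e^p$. Call $b_\e=C\e|\log\e|^{1/2}$. For every minimizer $L_\e$ there is a point $a$ of the torus such that, with $u(X)=|X-(a,\bb)|-1$:
\begin{enumerate}[(i)]
\item \textup{(Rate of homogenization)}
\[d_H(\Sigma_\e,\Sigma_0+a)+|L_\e\Delta(L_0+a)|\le C\e^{2/3}|\log\e|^{1/3}.\]
\item \textup{(Roughness at all scales)} For all $X,X'\in\Sigma_\e$,
\[|u(X)-u(X')|\le C\e^{2/3}|\log\e|^{1/3}\,\big(b_\e+|X-X'|\big)^{1/3}.\]
\item \textup{(Boundary layer)} In $\{z\ge b_\e\}$ the surface $\Sigma_\e$ is smooth, and its outer normal satisfies
\[|\nu-\nabla u|\le(b_\e/z)^{2/3}.\]
\end{enumerate}
\end{mainthm}

By (iii), the apparent contact angle measured at height $z$ differs from $\overline\theta_Y$ by $O((b_\e/z)^{2/3}+z)$. The boundary layer is thus only logarithmically thicker than the roughness itself. Our second result shows that the exponents in (i) and (ii) cannot be improved. Here $D_\ell(x)$ denotes a disk in the plane.

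\begin{mainthm}[see Theorem~\ref{thm: rough}]\label{thm: lower}
Assume also \textup{(A3)}. Then $C$ and the event in Theorem~\ref{thm: upper} can be chosen so that, in addition:
\begin{enumerate}[(i)]
\item \textup{(Every arc is rough)} For all $x\in\Gamma_\e$, all $\ell\in[\e|\log\e|^3,1]$, and all centers $a'$ with $|a'-a|\le1/C$,
\[\osc_{x'\in\Gamma_\e\cap D_\ell(x)}|x'-a'|\ge C^{-1}\e^{2/3}\ell^{1/3}|\log\e|^{-1/3}.\]
\item \textup{(The rate is optimal)} For every point $a'$ of the torus,
\[d_H(\Sigma_\e,\Sigma_0+a')\ge C^{-1}\e^{2/3}|\log\e|^{-1/3},\qquad |L_\e\Delta(L_0+a')|\ge C^{-1}\e^{2/3}|\log\e|^{-13/3}.\]
\end{enumerate}
\end{mainthm}

Together the theorems prove \eqref{eqn: prediction}, up to a factor $|\log\e|^{\pm1/3}$, on every arc and at every scale from $\e|\log\e|^3$ to $1$. The disorder is not assumed to be weak, Gaussian or isotropic. The results do not cover Cassie--Baxter states, which are included in the periodic theory of \cite{FK}. They concern global minimizers only, and we make no claim about the best powers of the logarithm.

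\medskip

The proofs never estimate the energy of the microscopic wiggles. When we displace the contact line, we also displace a thin strip of the solid underneath it, so that the wiggles keep their energy. This changes the solid, but only by a permutation of the independent variables near the strip. The minimal energy then changes by about the square root of the number of cells involved, which is the size of the gain in \eqref{eqn: prediction}. The result is a single inequality, Proposition~\ref{prop: comparison}, which implies both theorems. For displacements smaller than the width of the strip it bounds the force which the solid exerts on the line. For larger displacements it shows that a line which is too straight cannot be minimizing.

\subsection{Literature}
The elasticity of the contact line was computed by Joanny and de Gennes \cite{JdG}. The exponent $1/3$ comes from combining it with the argument of Imry and Ma \cite{IM}; see \cite{dG,RJ}, and see \cite{HM} for a replica calculation and a comparison with experiments. Moving contact lines are observed to be rougher \cite{MGR}. We know of no earlier proof of the equilibrium prediction.

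Homogenization of \eqref{eqn: energy} was established by Alberti and DeSimone \cite{AD} for periodic rough solids, and by Caffarelli and Mellet \cite{CM} for periodic chemical textures. Feldman and Kim \cite{FK} obtained rates for periodic rough solids. In $\R^3$ their $L^1$ rate is $\e^{\alpha-o(1)}$ and their boundary layer has thickness $\e^{(3+2\alpha)/9-o(1)}$, where $\alpha$ is the exponent in the stability inequality for spherical caps. The closest earlier result for random solids is due to Mellet and Nolen \cite{MN}, who proved an algebraic rate for flat chemically textured solids. These rates are obtained by comparing $E_\e$ with the homogenized energy. That comparison carries an error of order $\e$, so even with the sharp value $\alpha=1/2$, due to Pascale and Pozzetta \cite{PP}, it stops at $\e^{1/2}$. Large-scale regularity for the related Bernoulli problems in periodic media is developed in \cite{F,AF}.

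Shifting the environment along with an interface, and then using concentration of the minimal energy, is the method of Dembin, Elboim, Hadas and Peled \cite{DEHP}. It gives sharp exponents for Brownian disorder in \cite{DEP}; see also \cite{OPW,RW} for curves. The models in \cite{DEHP,DEP} have a quadratic energy and an environment whose law is exactly invariant under shears. Neither property holds for \eqref{eqn: energy}, and Section~\ref{sec: moving} supplies a substitute. Our lower bound is in the tradition of \cite{IM,AW}. The compactness argument in Section~\ref{sec: upper} is modeled on Simon's proof of the Schauder estimates \cite{Simon} and on the method of Avellaneda and Lin \cite{AL}. It uses the boundary regularity theorem of De Philippis and Maggi \cite{DPM}.

\subsection{Outline of the paper}
Section~\ref{sec: notation} fixes notation and states the known results which we use. Section~\ref{sec: minimizers} contains the basic properties of minimizers; their proofs follow standard lines and are given in the Appendix. In Section~\ref{sec: charts} we describe a drop which is close to a cap as a graph. The comparison inequality is proved in Section~\ref{sec: moving}. We deduce Theorem~\ref{thm: upper} from it in Section~\ref{sec: upper} and Theorem~\ref{thm: lower} in Section~\ref{sec: lower}.

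\section{Notation and background}\label{sec: notation}

\subsection{Constants}
Constants $C,c>0$ may depend on $p$ and on the law of the solid, including $M$ and $\kappa$. They do not depend on $\e$, $N$ or $\omega$. For sequences, $r_j\ll s_j$ means $r_j/s_j\to0$.

\subsection{Microscopic units}
From now on lengths are measured in units of $\e$. We put
\[R=1/\e,\qquad \T=(\R/N\Z)^2,\qquad H=\T\times(0,\infty),\qquad\Vol=R^3|L_0|,\]
so that $R$ is large and $CR\le N\le R^{p+1}$. We describe a drop by its preimage $L\subset H$ under $\Theta$. The map $\Theta$ moves only the layer $\{z<1\}$, and by a bounded amount, so it is enough to prove the theorems for these preimages.

Let $\Per(L;U)$ be the perimeter of $L$ in $U\cap H$, and let $A_L\subset\T$ be the trace of $L$ on $\{z=0\}$. Let $P_\omega(L;U)$ be the perimeter of $\Theta(L)$ in $\Theta(U\cap H)$, and let $|L|_\omega=|\Theta(L)|$. These are comparable to $\Per(L;U)$ and $|L|$, and they agree with them in $\{z\ge1\}$. The energy, its minimal value, and the homogenized energy are
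\[E_\omega(L)=P_\omega(L)+\int_{A_L}\beta,\qquad G(\omega)=\inf_{|L|_\omega=\Vol}E_\omega(L),\qquad \overline E(L)=\Per(L)+\bb\,|A_L|.\]
The \emph{free surface} $\Sigma$ of $L$ is the set of $X\in\overline H$ such that both $L$ and $H\setminus L$ have positive measure in every ball centered at $X$. Off $\Sigma$ the function $\one_L$ is locally constant. The contact line is $\Gamma=\Sigma\cap\{z=0\}$.

Applying (A2) to many periods of a truncation of $F$, we find for every $F\subset H$ of finite volume that
\begin{equation}\label{eqn: wenzel}
\Big|\int_{A_F}\beta\Big|\le(1-\kappa)P_\omega(F),\qquad\text{and so}\qquad E_\omega(F)\ge\kappa P_\omega(F).
\end{equation}
Applying \eqref{eqn: wenzel} to the level sets of $(\one_F-\one_{F'})(1-z/r)_+$ and using the coarea formula, we get for any two such sets and any $r>0$
\begin{equation}\label{eqn: lsc}
E_\omega(F)\ge P_\omega(F;\{z>r\})+\int_{A_{F'}}\beta-C\Per(F';\{z<r\})-\frac Cr|F\Delta F'|.
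\end{equation}

\subsection{Known results}\label{sec: known}
We use the following four results.

\step{The sessile drop} (\cite{Gonzalez}, \cite[Theorem 19.21]{Maggi}). Every set $F\subset\R^3_+$ of finite positive volume satisfies $\overline E(F)\ge\overline E(L_0)(|F|/|L_0|)^{2/3}$. Equality holds only for horizontal translates of dilates of $L_0$.

\step{Interior regularity} (De Giorgi's theorem, see \cite[Proposition 22.6 and Theorem 26.3]{Maggi}). For each $\eta>0$ there is $\delta>0$ with the following property. Suppose that $\Per(F;B_r)\le\Per(F';B_r)+\frac\delta r|F\Delta F'|$ whenever $F\Delta F'\Subset B_r$. Suppose also that in $B_r$ the set $F$ agrees with a half-space $\{X\cdot\nu_0<0\}$ outside of the slab $\{|X\cdot\nu_0|\le\delta r\}$. Then $\partial F\cap B_{cr}$ is the graph over $\nu_0^\perp$ of a function $g$ with $|\nabla g|+r^{1/4}[\nabla g]_{C^{1/4}}\le\eta$.

\step{Boundary regularity} (\cite[Theorem 3.1]{DPM}; see Sections 2 and 6 there for the convergence of the excess and for the wetting term). Let $\mathcal W=\{z>0,\ X\cdot\nu_0<0\}$, where $|\nu_0|=1$ and $\nu_0\cdot e_3=-\bb$. If local minimizers $F_j$ of $\overline E$ converge to $\mathcal W$ in $L^1_{\rm loc}$, then for large $j$ their free surfaces in $B_c$ are graphs which are bounded in $C^{1,1/2}$ up to $\{z=0\}$. This has the following consequence:
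\begin{equation}\label{eqn: liouville}
\text{if $F$ is a local minimizer and $r^{-1}F\to\mathcal W$ as $r\to\infty$, then $F$ is a translate of $\mathcal W$.}
\end{equation}
Indeed, the $C^{1/2}$ seminorm of the normal of $F$ in $B_{cr}$ is $O(r^{-1/2})$, so the free surface is planar.

\step{Concentration} (McDiarmid's inequality \cite{McD}). Let $\Phi$ be a function of $m$ independent variables which changes by at most $C$ when one variable is changed. Then $\P(|\Phi-\E\Phi|>\lambda\sqrt m)\le2\exp(-2\lambda^2/C^2)$. In particular, for any set $Q$ of cells and any fixed choice of signs,
\begin{equation}\label{eqn: sums}
\P\Big(\Big|\sum_{k\in Q}\pm(\beta_k-\bb)\Big|>\lambda\sqrt{\#Q}\Big)\le2e^{-c\lambda^2}.
\end{equation}

\section{Volume Constrained Minimizers}\label{sec: minimizers}

The first lemma is deterministic. Part (a) allows us to use competitors whose volume is slightly wrong.

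\begin{lem}\label{lem: basic}
For every $\omega$ the infimum $G(\omega)$ is attained. There are constants $\Lambda,r_0>0$ such that:
\begin{enumerate}[(a)]
\item $G(\omega)\le E_\omega(F)+\frac\Lambda R\big||F|_\omega-\Vol\big|$ for every $F\subset H$ of finite volume.
\item If $L$ is a minimizer, $X\in\overline H$ and $r\le r_0R$, then $\Per(L;B_r(X))\le Cr^2$. If moreover $X\in\Sigma$, then both $L$ and $H\setminus L$ occupy a volume at least $cr^3$ in $B_r(X)$.
\item $G$ is measurable, and it changes by at most $C$ when one $\omega_k$ is changed.
\end{enumerate}
\end{lem}

Let $\G_1$ be the event that $|\int_Q(\beta-\bb)|\le C\sqrt{|Q|\log R}$ for every lattice square $Q$ of side at most $R$. By \eqref{eqn: sums} and a union bound, $\G_1$ fails with probability at most $\frac13R^{-p}$ if $C$ is large. On this event, qualitative homogenization holds at all scales larger than $\sqrt{\log R}$. For $a\in\T$ we write
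\[u(X)=u_a(X)=|X-(a,\bb R)|-R,\]
and we call $\{u=0,\ z\ge0\}$ the \emph{reference cap}.

\begin{lem}\label{lem: qualitative}
Let $R_j\to\infty$, let $\omega^j\in\G_1$, and let $L_j$ be minimizers with free surfaces $\Sigma_j$.
\begin{enumerate}[(a)]
\item There are $a_j$ and $\delta_j\to0$ such that $H\cap\{u_{a_j}<-\delta_jR_j\}\subset L_j\subset\{u_{a_j}\le\delta_jR_j\}$.
\item Let $\sqrt{\log R_j}\ll r_j\ll R_j$ and $x_j\in\T$. A subsequence of $(L_j-x_j)/r_j$ converges in $L^1_{\rm loc}$ to a local minimizer $L_\infty$ of $\overline E$ in $\R^3_+$. Every limit of points of $(\Sigma_j-x_j)/r_j$ belongs to the free surface of $L_\infty$.
\end{enumerate}
\end{lem}

\section{Drops Close to a Spherical Cap}\label{sec: charts}

We measure the regularity of a drop by one length $b$. Define
\[h_b(r)=b^{2/3}(b+r)^{1/3}.\]
This modulus gives no flatness at scales below $b$, and gives flatness $(b/r)^{2/3}$ at scales $r\gg b$.

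\begin{DEF}
A minimizer $L$ is \emph{$(a,b)$-regular} if $H\cap\{u_a<-h_b(R)\}\subset L\subset\{u_a\le h_b(R)\}$ and
\[|u_a(X)-u_a(X')|\le h_b(|X-X'|)\qquad\text{for all }X,X'\in\Sigma.\]
\end{DEF}

We will show in Section~\ref{sec: upper} that one can take $b=C\sqrt{\log R}$. In this section and the next, $b$ is arbitrary.

\subsection{Charts}
Let $X_0$ be a point of the reference cap with $z=0$. The normal at $X_0$ has a component of at least $\sqrt{\kappa/2}$ along one of the four horizontal lattice directions. We take this direction to be $e_1$; the other three are handled by relabeling the coordinates. Write $y=(x_2,z)$. For a small constant $\delta_0$, the sphere near $X_0$ is a graph $x_1=f_0(y)$ over
\[Y=\{|y-y_0|_\infty<\delta_0R,\ z\ge0\},\qquad\text{with}\qquad|\nabla f_0|+R|D^2f_0|\le C.\]
In the \emph{window} $\N=\{(x_1,y):y\in Y,\ |x_1-f_0(y)|<\delta_0R\}$ we have
\begin{equation}\label{eqn: factor}
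x_1-f_0(y)=\zeta(X)u(X),\qquad c\le\zeta\le C,\qquad|\nabla\zeta|\le C/R,
\end{equation}
where $\zeta=1/(\nu\cdot e_1)$ on the sphere. We choose $\delta_0$ so that all of this also holds with $2\delta_0$. We call this a \emph{boundary chart}. Around points of the cap at height at least $\delta_0R/4$ we use smaller \emph{interior charts}, in which the normal direction replaces $e_1$ and the window lies in $\{z>cR\}$. The middle halves of a bounded number of charts cover a $cR$-neighborhood of the cap.

Let $\Psi(\xi)=\sqrt{1+|\xi|^2}$. The mean curvature and the contact angle of the cap are expressed by
\begin{equation}\label{eqn: cap}
-\div D\Psi(\nabla f_0)=2/R\quad\text{in }Y,\qquad D\Psi(\nabla f_0)\cdot e_z=\bb\quad\text{on }\{z=0\}.
\end{equation}

\subsection{The free surface as a graph}
The free surface need not be a graph near the solid, but it is one up to an error of order $b$.

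\begin{lem}\label{lem: graph}
There are $c_1,C_1$ with the following property. Let $L$ be $(a,b)$-regular with $1\le b\le c_1R$, and let $q=\lceil C_1b\rceil\ge5$. In each chart there is a function $f=f_0+w$ on $Y$ such that:
\begin{enumerate}[(a)]
\item $(f(y),y)\in\Sigma$. Inside $\N$, the set $L$ contains $\{x_1<f(y)-Cb\}$ and misses $\{x_1>f(y)\}$.
\item $|w|\le Ch_b(R)$ and $|w(y)-w(y')|\le Ch_b(|y-y'|)$.
\item In $\{z\ge q\}$ the function $f$ is smooth and $\Sigma\cap\N$ is its graph. With $\A=\int_0^1D^2\Psi(\nabla f_0+\lambda\nabla w)\,d\lambda$,
\[\div(\A\nabla w)=\mu,\qquad|\nabla w|+z^{1/4}[\nabla w]_{C^{1/4}}\le C\frac{h_b(z)}z .\]
The seminorm is taken on a disk of radius $cz$, and in interior charts $z$ is replaced by $R$. The number $\mu$ is the same in all charts, and $|\mu|\le Ch_b(R)/R^2$.
\item In a boundary chart, $\Sigma\cap\N\cap\{z\le1\}\subset\{|x_1-f(x_2,0)|\le q\}$, and $|f(x_2,0)-f(x_2',0)|\le q$ whenever $|x_2-x_2'|\le2$.
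\end{enumerate}
\end{lem}

\begin{proof}
We work in the chart of double size. Let $X,X'\in\Sigma\cap\N$, and let $\Delta$ be the absolute difference between the values of $x_1-f_0(y)$ at these points. We have
\begin{equation}\label{eqn: concave}
h_b(R)\,r/R\le C(r/R)^{2/3}h_b(r),
\end{equation}
so \eqref{eqn: factor} gives $\Delta\le Ch_b(|X-X'|)$. Since $|X-X'|\le C|y-y'|+\Delta$, Young's inequality yields
\[\Delta\le Ch_b(|y-y'|).\]
Each segment $\{y=\text{const}\}$ of the window starts inside $L$ and ends outside of it, so it meets $\Sigma$. Let $f(y)$ be the last intersection. Then (a) and (b) follow, with constants which do not depend on $C_1$. They imply (d) when $C_1$ is large.

For (c), let $X=(f(y),y)$ have height $z\ge q$, and let $r=c_2z$. By (a) and (b), $L$ agrees in $B_r(X)$ with a half-space outside of a slab of width $Ch_b(r)+Cr^2/R$. The half-space is bounded by a plane parallel to the tangent plane of $f_0$ at $y$. By Lemma~\ref{lem: basic}(a), $L$ minimizes perimeter in this ball up to the volume term $\Lambda/R$. We choose $c_2$ small, then $C_1$ large, then $c_1$ small, so that the interior regularity theorem applies. It shows that $\Sigma$ is the graph of $f$ over the disk of radius $cr$ about $y$, and that $|\nabla f|+r^{1/4}[\nabla f]_{C^{1/4}}\le C$ there.

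Since $L$ minimizes under a volume constraint, $\Sigma\cap\{z>1\}$ has constant mean curvature \cite[Theorem 17.20]{Maggi}, which we write as $2/R-\mu$. Thus $f$ is smooth, and subtracting \eqref{eqn: cap} gives the equation for $w$. On the disk write $w=w_1+\mu w_2$, where $\div(\A\nabla w_1)=0$, $\div(\A\nabla w_2)=1$, and $w_2$ vanishes on the boundary. Ellipticity gives $\sup|w_2|\ge cr^2$, and the maximum principle gives $|w-w_1|\le\osc w$. Hence $|\mu|r^2\le Ch_b(r)$. Taking $r$ comparable to $R$ gives the bound on $\mu$, and the interior Schauder estimate gives the bounds on $\nabla w$.
\end{proof}

Conversely, for $X,X'\in\Sigma$ in one window, \eqref{eqn: factor} gives
\begin{equation}\label{eqn: back}
|u(X)-u(X')|\le C|w(y)-w(y')|+Cb+Ch_b(R)|X-X'|/R.
\end{equation}
The term $Cb$ can be omitted when both points lie in $\{z\ge q\}$.

\section{Moving the Contact Line Together with the Solid}\label{sec: moving}

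We would like to shear the drop and to shear a strip of the solid in the same way. The law of the solid is preserved only if its rows are shifted by whole numbers of cells. For this reason the displacement at $z=0$ will be a step function. Each step tears the solid, but only near one point of the contact line, and the cost of the tears will be of lower order.

\subsection{Rearranging the solid}
A \emph{test} in the direction $e_1$ consists of the following deterministic data:
\begin{itemize}
\item an interval $I$ of the $x_2$ axis, with integer endpoints and length at most $R$;
\item functions $\gamma,n:I\to\Z$, constant on each interval $[j,j+1)$, with $|n|\le R$;
\item an integer $1\le W\le R$.
\end{itemize}
The curve $x_1=\gamma(x_2)$ is a guess for the position of the contact line, $W$ is the accuracy of the guess, and $n$ is the displacement. Define
\[\D=\{(i,j)\in\Z^2:[j,j+1)\subset I,\ |i-\gamma(j)|\le8W\},\qquad\D'=\{(i+n(j),j):(i,j)\in\D\}.\]
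Fix a permutation $T$ of $\D\cup\D'$ which preserves each row and satisfies $T(i,j)=(i+n(j),j)$ on $\D$. Extend it by the identity, and define the rearranged solid $\omega'$ by $\omega'_{Tk}=\omega_k$. Finally let $\overline W=20W+\max|n|$ and
\[U=\{x:x_2\in I,\ -\overline W<x_1-\gamma(x_2)<n(x_2)\},\qquad\Phi=G-\int_U\beta,\qquad\Xi=\Phi(\omega)-\Phi(\omega').\]

\begin{lem}\label{lem: Xi}
For every test, $\P\big(|\Xi|>\lambda\sqrt{|I|W}\big)\le4e^{-c\lambda^2}$.
\end{lem}

\begin{proof}
Condition on the variables outside of $\D\cup\D'$. At most $C|I|W$ variables remain, and $T$ only permutes them. So $\Phi(\omega)$ and $\Phi(\omega')$ have the same conditional law. By Lemma~\ref{lem: basic}(c), McDiarmid's inequality applies to each of them.
\end{proof}

\subsection{Staircases}
Let $x^*,q,K,l$ be integers with $K\ge4$ and $l\ge q\ge1$. The \emph{staircase} with center $x^*$ and step $q$ is the right-continuous version of
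\[n(x_2)=q\big(K-\lfloor|x_2-x^*|/l\rfloor\big)_+ .\]
Its \emph{height} is $t=Kq$ and its \emph{half-width} is $s=Kl$. It has $2K$ jumps of size $q$, at mutual distance at least $l$, and it is within $q$ of the tent function $t(1-|x_2-x^*|/s)_+$.

Fix a smooth function $\chi:[0,\infty)\to[-1,1]$ with $\chi=1$ on $[0,\frac14]$, $\chi=0$ on $[1,\infty)$ and $\int_0^1\chi=0$. We extend $n$ to $z\ge0$ by
\[\tau(x_2,z)=\chi(z/s)\,\frac1{2\sigma}\int_{x_2-\sigma}^{x_2+\sigma}n,\qquad\sigma=\max\{z,q\}.\]
Then $|\tau|\le t$, the support of $\tau$ lies in $\{|x_2-x^*|\le2s,\ z\le s\}$, and
\begin{equation}\label{eqn: means}
\int\tau\,dy=0,\qquad\int\tau(x_2,0)\,dx_2=\int n\,dx_2 .
\end{equation}
The gradient of the average in the definition of $\tau$ is at most $Cq/\sigma$ times the number of jumps within distance $\sigma$ of $x_2$. This number is at most $1+2\sigma/l$, and its integral in $x_2$ is $4K\sigma$. Therefore
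\begin{equation}\label{eqn: tau}
|\nabla\tau|\le C\Big(\frac q\sigma+\frac ts\Big)\le C,\qquad\sup_z\int|\nabla\tau|\,dx_2\le Ct,\qquad\int_{\{z>q\}}|\nabla\tau|^2\le C\Big(t^2+tq\log\frac sq\Big).
\end{equation}
The last bound is the integral in $z$ of the product of the first two.

\subsection{The comparison inequality}
Given $\gamma$ and a staircase $n_i$ with extension $\tau_i$, define
\[\mathcal L_i=\int_{\{z>q\}}D\Psi(\nabla f)\cdot\nabla\tau_i\,dy+\bb\int n_i\,dx_2,\qquad
Z_i^\pm=\int_I\int_{\gamma}^{\gamma\pm n_i}(\beta-\bb)\,dx_1\,dx_2 ,\]
where the inner integral is oriented. The first quantity is the first variation of the homogenized energy. The second is the random part of the wetting energy of the region swept by the displacement $\pm n_i$.

\begin{prop}\label{prop: comparison}
Let $L$ be an $(a,b)$-regular minimizer with $1\le b\le c_1R$, where $c_1$ is small, and fix a boundary chart. Consider a test with $n=\sum_i\alpha_in_i$, where $\alpha_i=\pm1$ and the $n_i$ are staircases with common parameters $K,l$ and with the step $q$ of Lemma~\ref{lem: graph}. Suppose that the intervals $(x_i^*-3s,x_i^*+3s)$ are disjoint subsets of $I$, and that
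\begin{equation}\label{eqn: guess}
I\times[0,s]\subset Y,\qquad q\le W,\qquad t+W\le c_1R,\qquad|f(\cdot,0)-\gamma|\le W\ \text{ on }I.
\end{equation}
Then
\begin{equation}\label{eqn: comparison}
0\le\Xi+\sum_i\Big[\alpha_i\mathcal L_i+Z_i^{\alpha_i}+C\Big(t^2+tq\log\frac sq+\frac{tW}q\Big)\Big].
\end{equation}
\end{prop}

\begin{proof}
Let $\tau=\sum_i\alpha_i\tau_i$, and let $J$ be the number of jumps of $n$. The drop fills one end of the window and misses the other, and $|\tau|\le t$. So we obtain a new drop $L'$ by applying the shear $(x_1,y)\mapsto(x_1+\tau(y),y)$ to the interface inside $\N$ and leaving $L$ unchanged elsewhere. We use $L'$ as a competitor for the solid $\omega'$, whose data we call $\Theta'$ and $\beta'$.

By Lemma~\ref{lem: graph}(d) and \eqref{eqn: guess}, $\gamma$ changes by at most $3W$ between adjacent rows, and over $I$ the set $\Sigma\cap\N\cap\{z\le1\}$ lies in $\{|x_1-\gamma|\le2W\}$. Together with (A1) this has two consequences. First, the two solids differ only where $|x_1-\gamma(x_2)|<\overline W$ and $x_2$ is within distance $1$ of the support of $n$. This region lies in the window if $c_1$ is small. Second, if $|x_1-\gamma(x_2)|\le2W+1$ and $x_2$ is at distance more than $2$ from the jumps, then
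\begin{equation}\label{eqn: match}
\Theta'(X+n(x_2)e_1)=\Theta(X)+n(x_2)e_1,\qquad\beta'(x+n(x_2)e_1)=\beta(x).
\end{equation}

\step{The liquid-vapor energy.} The shear preserves $y$, so we may split the interface according to the value of $y$.

In $\{z>q\}$ the graph of $f$ is replaced by the graph of $f+\tau$. Since $D^2\Psi\le\mathrm{Id}$, the area increases by at most the integral of $D\Psi(\nabla f)\cdot\nabla\tau+\frac12|\nabla\tau|^2$.

If $z\le q$ and $x_2$ is at distance more than $q$ from the jumps, then $\tau=n$ is locally constant. The interface is translated, and by \eqref{eqn: match} its energy does not change at all.

If $z\le q$ and $x_2$ is within distance $q$ of a given jump, then by Lemma~\ref{lem: graph}(a),(b) the interface lies in a ball of radius $Cq$. It has area at most $Cq^2$ by Lemma~\ref{lem: basic}(b), and so does its image because $|\nabla\tau|\le C$. Altogether,
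\begin{equation}\label{eqn: LV}
P_{\omega'}(L')-P_\omega(L)\le\int_{\{z>q\}}\Big(D\Psi(\nabla f)\cdot\nabla\tau+\tfrac12|\nabla\tau|^2\Big)\,dy+CJq^2 .
\end{equation}

\step{The wetting energy.} The trace $A_{L'}$ is obtained by shifting $A_L$ by $\tau(x_2,0)$. Let $A''$ be obtained by shifting it by $n(x_2)$. The two shifts differ only within distance $q$ of the jumps, and there by at most $Cq$. On each line $\{x_2=\text{const}\}$ of the window, $A_L$ is a half-line up to an interval of length $Cb$. Hence $|A_{L'}\Delta A''|\le CJq^2$.

Over $I$, in the window, write $\one_{A_L}=\one_{\{x_1<\gamma\}}+g$, so that $g$ is supported in $\{|x_1-\gamma|\le2W\}$. Then $\one_{A''}=\one_{\{x_1<\gamma+n\}}+g(\cdot-ne_1)$. By \eqref{eqn: match}, the integrals of $\beta g$ and of $\beta'g(\cdot-ne_1)$ along a line $\{x_2=\text{const}\}$ are equal, unless $x_2$ is within distance $2$ of a jump. In that case they differ by at most $CW$. To the left of $\gamma-\overline W$ nothing has changed. We conclude that
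\begin{equation}\label{eqn: SL}
\int_{A_{L'}}\beta'-\int_{A_L}\beta\le\int_U(\beta'-\beta)+\int_I\int_\gamma^{\gamma+n}\beta\,dx_1\,dx_2+CJ(q^2+W).
\end{equation}

\step{The volume.} By \eqref{eqn: means} we have $|L'|=|L|$. So $|L'|_{\omega'}-\Vol$ comes only from the part of the layer $\{z<1\}$ where the solid or the drop has changed. This part has volume at most $Cs(W+t)$ for each staircase. As $s\le R$, the penalty in Lemma~\ref{lem: basic}(a) is at most $C(W+t)$ for each staircase.

\medskip

Now apply Lemma~\ref{lem: basic}(a) to $\omega'$ and $L'$, and use $E_\omega(L)=G(\omega)$. The terms $G(\omega)-G(\omega')$ and $\int_U(\beta'-\beta)$ add up to $\Xi$. Each staircase has $2K=2t/q$ jumps, so \eqref{eqn: LV}, \eqref{eqn: SL} and \eqref{eqn: tau} give \eqref{eqn: comparison}.
\end{proof}

\subsection{Tracks}
Inequality \eqref{eqn: comparison} is deterministic, and the test to which we apply it will depend on the minimizer. To use Lemma~\ref{lem: Xi} we must choose it from a family of polynomial size. A \emph{track} is a function
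\[\gamma(x_2)=\Big\lfloor k_1+\sqrt{\rho^2-(\lfloor x_2\rfloor-k_2)^2}\Big\rfloor,\qquad k\in(\Z/N\Z)^2,\quad\rho\in\Z\cap[1,2R],\]
which is defined on $I$ and changes by at most $C_2$ between adjacent rows. We fix $C_2$ so that the following holds. If the center and radius of a circle are within $cR$ of those of the base of the reference cap, then in any boundary chart this circle is within a bounded distance of a track, measured along $e_1$. There are at most $R^C$ tracks, counting all intervals and all four directions.

\section{Large-Scale Regularity and the Rate of Homogenization}\label{sec: upper}

Let $\G_2$ be the event that
\[|\Xi|\le C\sqrt{|I|W\log R}\qquad\text{and}\qquad|Z^\pm|\le C\sqrt{st\log R}\]
for every test in which $\gamma$ is a track and $n$ is a single staircase or its negative. By Lemma~\ref{lem: Xi}, \eqref{eqn: sums} and a union bound, $\G_2$ fails with probability at most $\frac13R^{-p}$ if $C$ is large. Our goal in this section is the following.

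\begin{thm}\label{thm: regular}
There is $B$ such that, for large $R$ and $\omega\in\G_1\cap\G_2$, every minimizer is $(a,B\sqrt{\log R})$-regular for some $a$.
\end{thm}

We will show that a drop which is regular with a parameter $b\gg\sqrt{\log R}$ is also regular with the parameter $b/2$. At the scale $b$ the improvement comes from the homogenized nonlinear problem. At larger scales it comes from the linearized problem, and the difficulty is to identify the boundary condition. This is the role of the comparison inequality.

\subsection{The force on the contact line}

\begin{lem}\label{lem: force}
Let $\omega\in\G_2$ and let $L$ be $(a,b)$-regular with $1\le b\le cR$. In a boundary chart, consider a staircase with step $q$ such that $[x^*-3s,x^*+3s]\times[0,s]\subset Y$ and $t\le h_b(s)$. Then
\[\Big|\int_{\{z>q\}}\A\nabla w\cdot\nabla\tau\Big|\le C\Big(t^2+tq\log\frac sq+\frac{t\,h_b(s)}q+\sqrt{s\,h_b(s)\log R}\Big).\]
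\end{lem}

\begin{proof}
Let $I=[x^*-3s,x^*+3s]$. On $I$, the function $f(\cdot,0)$ is within $Ch_b(s)$ of the circular arc $f_0(\cdot,0)+w(x^*,0)$. So \eqref{eqn: guess} holds for some track $\gamma$ and $W=\lceil Ch_b(s)\rceil$. Proposition~\ref{prop: comparison}, applied with both signs, shows that $|\mathcal L|$ is bounded by the right side above.

Integrating by parts and using \eqref{eqn: cap} and \eqref{eqn: means}, we get
\[\int_{\{z>0\}}D\Psi(\nabla f_0)\cdot\nabla\tau+\bb\int n=0.\]
By \eqref{eqn: tau} the region $\{z<q\}$ contributes at most $Ctq$ to this identity. Subtract it from $\mathcal L$ and use $D\Psi(\nabla f)-D\Psi(\nabla f_0)=\A\nabla w$.
\end{proof}

\subsection{The linearized problem}
In this subsection and the next we fix a sequence $R_j\to\infty$, solids $\omega^j\in\G_1\cap\G_2$, and $(a_j,b_j)$-regular minimizers $L_j$ with
\begin{equation}\label{eqn: regime}
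\sqrt{\log R_j}\ll b_j\ll R_j .
\end{equation}
We pass to subsequences without relabeling.

\begin{lem}\label{lem: neumann}
Let either $b_j\ll s_j\ll R_j$ or $s_j=R_j$, and put $h_j=h_{b_j}(s_j)$. Let $y_j\in\{z=0\}$ lie in the middle half of a boundary chart, and define
\[v_j(y)=\frac{w_j(y_j+s_jy)-w_j(y_j)}{h_j}.\]
A subsequence converges, locally uniformly up to $\{z=0\}$, to a function $v$ with $|v(y)-v(y')|\le C|y-y'|^{1/3}$ and $|\nabla v|\le Cz^{-2/3}$. For every smooth compactly supported $\psi$, which need not vanish on $\{z=0\}$,
\begin{equation}\label{eqn: neumann}
\mathcal B(\psi):=\int_{\{z>0\}}\big(\A_\infty\nabla v\cdot\nabla\psi+\overline\mu\,\psi\big)\,dy=0 .
\end{equation}
Here $\A_\infty$ is the limit of $D^2\Psi(\nabla f_0)$ in the rescaled variables and $\overline\mu=\lim\mu_js_j^2/h_j$. If $s_j\ll R_j$, then $v$ is defined on the whole half-plane, $\A_\infty$ is constant, and $\overline\mu=0$.
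\end{lem}

\begin{proof}
By Lemma~\ref{lem: graph},
\[|v_j(y)-v_j(y')|\le C(b_j/s_j+|y-y'|)^{1/3},\qquad|\nabla v_j|\le Cz^{-2/3}\ \text{ for }z\ge q_j/s_j,\]
and $|\mu_j|s_j^2/h_j\le C(s_j/R_j)^{5/3}$. We also have $C^{1,1/4}$ bounds away from $\{z=0\}$. This gives the convergence, which holds in $C^1_{\rm loc}(\{z>0\})$ as well. Since $h_j\ll s_j$, the gradients $\nabla w_j$ tend to zero at heights comparable to $s_j$. Hence $\A\to\A_\infty$, and $\div(\A_\infty\nabla v)=\overline\mu$ in $\{z>0\}$.

Because $\nabla v$ is locally integrable up to the boundary, $\mathcal B(\psi)$ makes sense for Lipschitz $\psi$ with compact support. If $\psi=0$ on $\{z=0\}$, then cutting $\psi$ off near the boundary and using dominated convergence gives $\mathcal B(\psi)=0$. So $\mathcal B(\psi)$ depends only on the trace of $\psi$, and it is continuous in the Lipschitz norm of traces with a fixed compact support. A smooth trace is the limit in this norm of its piecewise linear interpolants. It therefore suffices to treat traces of the form
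\[g(x_2)=(1-|x_2-x^*|/\varrho)_+\qquad\text{with $\varrho$ small.}\]

Fix such a $g$ and a small $\delta>0$. Take the staircase with step $q_j$ and
\[K_j=\lfloor\delta h_j/q_j\rfloor,\qquad l_j=\lfloor\varrho s_j/K_j\rfloor,\]
centered at the integer nearest to the point which corresponds to $x^*$. Since $b_j\ll h_j\ll s_j$, both $K_j$ and $l_j/q_j$ tend to infinity. The height satisfies $t_j/h_j\to\delta$, and the half-width divided by $s_j$ tends to $\varrho$. So Lemma~\ref{lem: force} applies if $\delta$ is small in terms of $\varrho$.

In the rescaled variables $n/t_j\to g$ uniformly. Hence $\psi_j=\tau/t_j$ and its gradient converge, locally uniformly in $\{z>0\}$, to
\[\psi(x_2,z)=\chi(z/\varrho)\,\frac1{2z}\int_{x_2-z}^{x_2+z}g\]
and its gradient. The function $\psi$ is Lipschitz, has trace $g$, and has integral zero. Dividing the estimate of Lemma~\ref{lem: force} by $t_jh_j$, and using $h_j^3\ge b_j^2s_j$, we obtain for large $j$
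\[\Big|\int_{\{z>q_j/s_j\}}\A\nabla v_j\cdot\nabla\psi_j\Big|\le C\Big(\delta+\Big(\frac{b_j}{s_j}\Big)^{1/3}\log\frac{s_j}{b_j}+\frac1{b_j}+\frac{\sqrt{\log R_j}}{\delta\,b_j}\Big).\]
By \eqref{eqn: regime} the right side tends to $C\delta$. On the left, $\int|\nabla\psi_j|\,dx_2\le C$ at each height by \eqref{eqn: tau}. The heights below $r$ therefore contribute at most $C\int_0^rz^{-2/3}\,dz$, uniformly in $j$, and we can pass to the limit. This gives $|\mathcal B(\psi)|\le C\delta$. Since $\psi$ does not depend on $\delta$, we conclude that $\mathcal B(\psi)=0$.
\end{proof}

\subsection{Improving the modulus}
We write $u_j=u_{a_j}$. First we consider scales which are small compared to the drop.

\begin{lem}\label{lem: small}
If $X_j,X_j'\in\Sigma_j$ and $|X_j-X_j'|\ll R_j$, then $|u_j(X_j)-u_j(X_j')|\ll h_{b_j}(|X_j-X_j'|)$.
\end{lem}

\begin{proof}
Let $s_j=b_j+|X_j-X_j'|$ and $h_j=h_{b_j}(s_j)$, which is comparable to the right side. Let $z_j$ be the height of $X_j$. The two points lie in the middle half of one chart, and by \eqref{eqn: concave} the last term in \eqref{eqn: back} is $o(h_j)$. It suffices to treat three cases.

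\step{Far from the solid: $z_j\gg s_j$.} By Lemma~\ref{lem: graph}(c), the values of $w_j$ at the two points differ by at most $Cs_j(b_j/z_j)^{2/3}\le Ch_j(s_j/z_j)^{2/3}=o(h_j)$. We conclude by \eqref{eqn: back}, without the term $Cb$.

\step{Intermediate scales: $z_j\le Cs_j$ and $s_j\gg b_j$.} Apply Lemma~\ref{lem: neumann} at the point below $X_j$. The limit $v$ solves a homogeneous conormal problem with constant coefficients in the half-plane. After a linear change of variables and an even reflection it is harmonic in the plane, by Weyl's lemma. It grows sublinearly, so it is constant. Thus the values of $w_j$ differ by $o(h_j)$. Since $b_j\ll h_j$, we conclude by \eqref{eqn: back}.

\step{The smallest scale: $z_j\le Cs_j$ and $s_j\le Cb_j$.} Apply Lemma~\ref{lem: qualitative}(b) with $r_j=b_j$ at the point below $X_j$. In the rescaled variables, $(u_j-u_j(X_j))/b_j$ converges locally uniformly to an affine function. Its gradient $\nu_0$ is a unit vector with $\nu_0\cdot e_3=-\bb$. By Lemma~\ref{lem: graph}(a),(b), the limit $L_\infty$ contains $\R^3_+\cap\{X\cdot\nu_0<-C(1+|X|)^{1/3}\}$ and misses $\{X\cdot\nu_0>C(1+|X|)^{1/3}\}$. By \eqref{eqn: liouville} its free surface lies in a plane normal to $\nu_0$. The limits of $X_j$ and $X_j'$ both lie in this plane, so $u_j(X_j)-u_j(X_j')=o(b_j)$.
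\end{proof}

At the scale of the drop we must allow for translations.

\begin{lem}\label{lem: large}
Let $h_j=h_{b_j}(R_j)$. Along a subsequence there are points $a_j'$ with $|a_j'-a_j|\le Ch_j$ such that $\sup_{\Sigma_j}|u_{a_j'}|\ll h_j$.
\end{lem}

\begin{proof}
Rescale by $R_j$ about $a_j$. The functions $u_j/h_j$ on $\Sigma_j$ are bounded, and they are H\"older continuous up to a vanishing error. So they converge uniformly to a function $\varphi$ on the unit cap $\Sigma_0$. In each chart $w_j/h_j$ converges to a function $v$, and $\varphi=(\nu\cdot e_1)v$ by \eqref{eqn: factor}. We have $\div(\A_\infty\nabla v)=\overline\mu$ in every chart, and \eqref{eqn: neumann} holds in the boundary charts. Since $\nabla v\in L^r$ for $r<3/2$ and $\A_\infty$ is smooth, $v$ is smooth up to the boundary by the $L^r$ theory of the conormal problem.

When $f_0$ is perturbed in the direction $v$, the derivative of the mean curvature is $-\div(\A_\infty\nabla v)$. The derivative of $\nu\cdot e_3$ along the contact line is $-e_z\cdot\A_\infty\nabla v$. Both quantities are constant on the cap, so their derivatives depend only on the normal displacement $\varphi$. Computing with a radial graph, they equal $-(\Delta+2)\varphi$ and $\bb\varphi-e_3\cdot\nabla\varphi$. Use the polar angle $\vartheta\in[0,\vartheta_0]$ on $\Sigma_0$, where $\cos\vartheta_0=-\bb$. Then
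\begin{equation}\label{eqn: jacobi}
\Delta\varphi+2\varphi=\overline\mu,\qquad\partial_\vartheta\varphi=\cot\vartheta_0\,\varphi\ \text{ at }\vartheta=\vartheta_0,\qquad\int_{\Sigma_0}\varphi=0 .
\end{equation}
The last condition holds because $|L_j|-\Vol$ equals $h_jR_j^2(\int\varphi+o(1))$, while the volume constraint shows that it is $O(R_j^2)$.

Expand $\varphi$ in a Fourier series in the azimuth. The regular solutions for the zero mode are $\overline\mu/2+c\cos\vartheta$, and the boundary condition selects $\frac{\overline\mu}2(1+\bb\cos\vartheta)$. This has a fixed sign, so $\overline\mu=0$. A mode of order $k\ge1$, written as $g(\vartheta)\sin\vartheta$, satisfies
\[(\sin^3\vartheta\;g')'=(k^2-1)\sin\vartheta\;g,\qquad g'(\vartheta_0)=0 .\]
Multiplying by $g$ and integrating, we find that $g$ is constant for $k=1$ and zero for $k\ge2$. Thus $\varphi=\xi\cdot\nu$ for a horizontal vector $\xi$. Put $a_j'=a_j+h_j\xi$. Then on $\Sigma_j$ we have $u_{a_j'}=u_j-h_j\,\xi\cdot\nabla u_j+O(h_j^2/R_j)=o(h_j)$.
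\end{proof}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of Theorem~\ref{thm: regular}]
For a minimizer $L$, let $b^*(L)$ be the infimum of all $b\ge1$ such that $L$ is $(a,b)$-regular for some $a$. If the theorem fails, there is a sequence with $R_j\to\infty$ and $b^*(L_j)\gg\sqrt{\log R_j}$. Since $h_b\ge b$, Lemma~\ref{lem: qualitative}(a) gives $b^*(L_j)\le2\delta_jR_j\ll R_j$. Choose $a_j$ and $b_j\le\frac32b^*(L_j)$ such that $L_j$ is $(a_j,b_j)$-regular. Then \eqref{eqn: regime} holds. Take $a_j'$ from Lemma~\ref{lem: large}. We claim that
\begin{equation}\label{eqn: ratio}
\sup_{X,X'\in\Sigma_j}\frac{|u_{a_j'}(X)-u_{a_j'}(X')|}{h_{b_j}(|X-X'|)}\to0 .
\end{equation}
For pairs with $|X_j-X_j'|\ge cR_j$ the ratio tends to zero by Lemma~\ref{lem: large}. For pairs with $|X_j-X_j'|\ll R_j$ it tends to zero by Lemma~\ref{lem: small} and \eqref{eqn: concave}, because $|\nabla(u_{a_j'}-u_j)|\le Ch_{b_j}(R_j)/R_j$ near the cap. Every sequence of pairs has a subsequence of one of these two kinds, so \eqref{eqn: ratio} follows.

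Now $h_{b/2}\ge\frac12h_b$. The two sets $H\cap\{\pm u_{a_j'}>\frac12h_{b_j}(R_j)\}$ are connected, and by Lemma~\ref{lem: large} they do not meet $\Sigma_j$ for large $j$. Together with \eqref{eqn: ratio}, this shows that $L_j$ is $(a_j',b_j/2)$-regular. This is a contradiction, since $b_j/2<b^*(L_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: upper}]
Take $b=B\sqrt{\log R}$, so that $h_b(R)\le C(R\log R)^{1/3}$. Part (ii) is the modulus in the definition of regularity. Part (i) follows from Lemma~\ref{lem: graph}(a),(b). For (iii), Lemma~\ref{lem: graph}(c) gives $|\nu-\nabla u|\le C|\nabla w|+C|w|/R\le C(b/z)^{2/3}$ when $z\ge q$. Finally, multiply all lengths by $\e$.
\end{proof}

\section{Lower Bounds for the Roughness}\label{sec: lower}

In this section we assume (A3) and put $b=B\sqrt{\log R}$.

\begin{thm}\label{thm: rough}
For large $R$ the following holds with probability at least $1-R^{-p}$. Every minimizer is $(a,b)$-regular for some $a$, and for all $x\in\Gamma$, $\frac12(\log R)^3\le\ell\le R$ and $|a'-a|\le cR$,
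\[\osc_{x'\in\Gamma\cap D_\ell(x)}|x'-a'|\ge c\,(\ell/\log R)^{1/3}.\]
\end{thm}

Suppose that an arc of the contact line stays in a very thin strip. Moving this strip is cheap, since $\Xi$ is of order $\sqrt{sW}$, while the swept region has an energy of order $\sqrt{st}$ with $t$ much larger than $W$. We need this energy to be negative, and we also need to control the first variation $\mathcal L$. Both are achieved by using only those places where the swept energy is negative in \emph{both} directions. There we are free to choose the sign of the displacement.

\begin{lem}\label{lem: favorable}
There is $c_3>0$ such that, for every track and every staircase supported in $I$ with $1/c_3\le t\le s$,
\[\P\big(Z^+\le-c_3\sqrt{st}\ \text{ and }\ Z^-\le-c_3\sqrt{st}\big)\ge c_3 .\]
\end{lem}

\begin{proof}
We have $Z^\pm=\pm\sum_{k\in Q^\pm}(\beta_k-\bb)$, where $Q^\pm$ is the set of cells between $\gamma$ and $\gamma\pm n$. Each of these sets has between $st$ and $2st$ cells. Since the increments of $\gamma$ are bounded, each has perimeter at most $Cs$.

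Remove from $Q^\pm$ the cells within distance $2$ of $Q^\mp$, and call the resulting sums $\widetilde Z^\pm$. They are independent by (A1). They have mean zero and variance $\varsigma^2\#Q^\pm+O(s)$, which is at least $cst$ when $t$ is large. By \eqref{eqn: sums} their fourth moments are at most $C(st)^2$. H\"older's inequality now shows that the negative part of $\widetilde Z^\pm$ has expectation $\frac12\E|\widetilde Z^\pm|\ge c\sqrt{st}$. By the Paley--Zygmund inequality, $\P(\widetilde Z^\pm\le-c\sqrt{st})\ge c$. So these two events occur together with probability at least $c^2$.

The differences $Z^\pm-\widetilde Z^\pm$ have variance at most $Cs$. By Chebyshev's inequality they exceed $\frac c2\sqrt{st}$ with probability at most $C/t$, which is less than $c^2/2$ for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rough}]
Call a staircase \emph{favorable} for a track if the event of Lemma~\ref{lem: favorable} occurs.

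\step{The good event.} Let $m=\lceil C_3\log R\rceil$. Consider a track on an interval $I$ of length $6ms\le R$, and divide $I$ into $m$ equal parts. At the center of each part place a staircase $n_i$, with common parameters satisfying $1/c_3\le t\le s$. There are at most $R^C$ such arrangements, where $C$ does not depend on $C_3$.

The staircases in one arrangement are favorable independently of each other. By Chernoff's inequality, at least $c_3m/2$ of them are favorable, except with probability $e^{-c_3m/8}$. We fix $C_3$ so that this holds for all arrangements outside of an event of probability $\frac16R^{-p}$.

For each arrangement consider the tests with $W\le R$ and $n=\sum_i\alpha_in_i$, where $\alpha\in\{-1,0,1\}^m$. Since $3^m$ is a power of $R$, Lemma~\ref{lem: Xi} shows that outside of an event of probability $\frac16R^{-p}$ all of these tests satisfy
\begin{equation}\label{eqn: Xi lower}
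|\Xi|\le C\sqrt{msW\log R}\le Cm\sqrt{sW}.
\end{equation}
From now on we assume both properties, and also that $\omega\in\G_1\cap\G_2$. Then Theorem~\ref{thm: regular} applies.

\step{Choice of the test.} We may assume that $\ell\le cR$. Let $\eta$ be the oscillation to be estimated, and take the boundary chart centered at the point of the reference circle nearest to $x$. By Lemma~\ref{lem: graph}(a),(b), the points $(f(x_2',0),x_2')$ belong to $\Gamma\cap D_\ell(x)$ when $|x_2'-x_2|\le c\ell$. They are within $\eta$ of the circle through $x$ with center $a'$. So there is a track $\gamma$ with $|f(\cdot,0)-\gamma|\le C_4(\eta+1)$ on this interval.

Let $s_0=c\ell/m$, with $c$ so small that the interval contains an interval $I$ with integer endpoints of any length up to $6ms_0$. Then $s_0\ge c(\log R)^2$. Since $q\le C\sqrt{\log R}$, we have $q\log s_0=o(s_0^{1/3})$ as $R\to\infty$, uniformly in $\ell$. For a small constant $\delta$ put
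\[K=\lfloor\delta s_0^{1/3}/q\rfloor,\qquad l=\lfloor s_0/K\rfloor,\qquad W=\lceil\delta^2s_0^{1/3}\rceil .\]
For large $R$ we have $s=(1+o(1))s_0$, $t=(1+o(1))\delta s_0^{1/3}$ and $q\le W$.

\step{The contradiction.} Suppose that $C_4(\eta+1)\le W$, so that \eqref{eqn: guess} holds. Discard the staircases which are not favorable. For each of the others choose $\alpha_i=\pm1$ such that $\alpha_i\mathcal L_i\le0$. Proposition~\ref{prop: comparison} and \eqref{eqn: Xi lower} give
\[0\le Cm\sqrt{sW}-\frac{c_3^2}2\,m\sqrt{st}+Cm\Big(t^2+tq\log\frac sq+\frac{tW}q\Big).\]
Dividing by $ms_0^{2/3}$, we get
\[0\le C\delta-c\,\delta^{1/2}+C\delta^2+o(1),\]
where $C$ and $c$ do not depend on $\delta$. This is false when $\delta$ is a small constant and $R$ is large. Hence $C_4(\eta+1)>W$, which implies $\eta\ge c(\ell/\log R)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: lower}]
Part (i) is Theorem~\ref{thm: rough} in the original units. For (ii), suppose first that $|a'-a|\ge Ch_b(R)$ with $C$ large. The two caps are then at Hausdorff distance at least $c\min\{|a'-a|,R\}$, and their symmetric difference has volume at least $cR^2\min\{|a'-a|,R\}$. Both bounds follow from Theorem~\ref{thm: upper}(i) and the triangle inequality.

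Otherwise $L$ is $(a',Cb)$-regular, by \eqref{eqn: concave}. By Theorem~\ref{thm: rough} with $\ell=R$, there is a point of $\Gamma$ where $|u_{a'}|\ge\eta:=c(R/\log R)^{1/3}$. This is the bound for the Hausdorff distance. Now use a chart for the center $a'$ around this point. By Lemma~\ref{lem: graph}(b), $|w|\ge c\eta$ on a half-disk of radius $r=c\eta^3/b^2$. Since $\eta$ is much larger than $b$, Lemma~\ref{lem: graph}(a) shows that the symmetric difference has volume at least
\[c\eta r^2\ge cR^{7/3}(\log R)^{-13/3}.\]
The layer $\{z<1\}$ contributes only $O(R^2)$ when we pass from $L$ to $\Theta(L)$. Dividing by $R^3$ completes the proof.
\end{proof}

\appendix
\section{}

The arguments below adapt standard ones, see \cite{CM,FK,Maggi}.

\subsection{Proof of Lemma~\ref{lem: basic}}
\leavevmode

\step{Part (a).} A ball placed above $\{z=1\}$ gives $G\le CR^2$. Since $E_\omega\ge0$ and $\Lambda$ can be taken large, we may assume that $E_\omega(F)\le CR^2$ and $|F|_\omega\ge\Vol/2$. By \eqref{eqn: wenzel}, $\Per(F)\le CR^2$. Almost every vertical line which meets $F$ crosses its boundary, so
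\[|F\cap\{z<1\}|_\omega\le C\Per(F)\le\Vol/4 .\]
Stretch the rest of $F$ by $(x,z)\mapsto(x,1+\lambda(z-1))$, where $\lambda>0$ is chosen to restore the volume. Then $(\lambda-1)_+\le4\big||F|_\omega-\Vol\big|/\Vol$, and the energy increases by at most $C(\lambda-1)_+R^2$. This proves (a). After doubling $\Lambda$, the minimizers of the penalized energy on the right side of (a) are exactly the volume constrained minimizers.

\step{Part (b).} Let $F=L\cap B_r(X)$ and $\mathcal V(r)=|F|$. Comparing $L$ with $L\setminus B_r(X)$ gives, for almost every $r$,
\[P_\omega(F)+\int_{A_F}\beta\le C\mathcal V'(r)+C\mathcal V(r)/R .\]
By \eqref{eqn: wenzel} the left side is at least $c\Per(F)$. This gives the perimeter bound. With the isoperimetric inequality in the half-space it also gives $\mathcal V^{2/3}\le C\mathcal V'$ for $r\le r_0R$. Hence $\mathcal V(r)\ge cr^3$ provided that $\mathcal V>0$ for all radii. Comparing $L$ with $L\cup(B_r(X)\cap H)$ gives the same bound for the complement.

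\step{Existence.} If $F_j\to F'$ in $L^1$, apply \eqref{eqn: lsc} to $F_j$, let $j\to\infty$, and then let $r\to0$. This shows that $E_\omega$ is lower semicontinuous. So the penalized energy has a minimizer among subsets of $\{z\le z_1\}$, and its volume is at most $CR^3$. The lower volume bound in (b) applies to it, since the proof only removes liquid. It is therefore covered by a bounded number of balls of radius $r_0R$.

Horizontal slabs in $\{z>1\}$ which contain no liquid can be deleted without changing the volume or raising the energy. So we may take the minimizer inside $\{z\le CR\}$, with $C$ independent of $z_1$. Cutting off a competitor at a large height does not raise $E_\omega$, and it changes the volume arbitrarily little. Hence this set is a minimizer without any restriction on the height.

\step{Part (c).} The same use of \eqref{eqn: lsc} shows that $G$ is a lower semicontinuous function of $(\Theta,\beta)\in C^0\times L^1$ on the class of admissible solids. Thus it is measurable. Changing one $\omega_k$ alters the solid only over nine cells. By (b), this changes the energy and the volume of a minimizer by at most $C$. Now apply (a). \qed

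\subsection{Proof of Lemma~\ref{lem: qualitative}}
Rescale by $r_j$, where $r_j=R_j$ in part (a), and call the rescaled energies $E_j$. The rough layer has thickness $1/r_j\to0$. By the definition of $\G_1$, the rescaled functions $\beta$ converge weakly-$*$ to $\bb$, wherever the origin is placed. So for a fixed bounded set $F$ of finite perimeter, and for uniformly bounded sets $F_j\to F$ in $L^1$,
\begin{equation}\label{eqn: gamma}
E_j(F)\to\overline E(F),\qquad\liminf_jE_j(F_j)\ge\overline E(F).
\end{equation}
The second statement follows from \eqref{eqn: lsc} with $F'=F$, since that inequality is invariant under scaling.

\step{Part (b).} We keep the name $L_j$ for the rescaled sets. Compactness, and the statement about the free surfaces, follow from Lemma~\ref{lem: basic}(b). Let $F$ differ from $L_\infty$ in a bounded set. Choose a larger ball $B_\rho$ whose boundary carries no perimeter of any of these sets, and such that along a subsequence $\one_{L_j}\to\one_{L_\infty}$ in $L^1(\partial B_\rho)$. Use $(F\cap B_\rho)\cup(L_j\setminus B_\rho)$ in Lemma~\ref{lem: basic}(a). The penalty is $O(r_j/R_j)$, so
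\[E_j(L_j\cap B_\rho)\le E_j(F\cap B_\rho)+o(1).\]
By \eqref{eqn: gamma}, $\overline E(L_\infty\cap B_\rho)\le\overline E(F\cap B_\rho)$. The two sets agree near $\partial B_\rho$, so $L_\infty$ is a local minimizer.

\step{Part (a).} As above, the rescaled drop is covered by a bounded number of closed balls of radius $r_0$ centered on it. The connected components of their union divide the drop into clusters. Each cluster has bounded diameter and volume at least $c$. Since $N\ge CR$, each cluster lifts to $\R^3_+$. Translate each one horizontally to the origin, and lower those which lie above height $1$ until they reach that height. This does not change their energies or volumes.

Along a subsequence the clusters converge to sets $F^1,\dots,F^k$ of positive volume, with $\sum_i|F^i|=|L_0|$. Using $L_0$ as a competitor in Lemma~\ref{lem: basic}(a), and then \eqref{eqn: gamma}, we get $\sum_i\overline E(F^i)\le\overline E(L_0)$. By the sessile drop inequality and the strict concavity of the power $2/3$, we have $k=1$, and $F^1$ is a horizontal translate of $L_0$. In particular this cluster was not lowered.

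The density estimates now show that the free surfaces lie in arbitrarily small neighborhoods of the cap. The two components of the complement of such a neighborhood in $H$ are therefore filled with liquid and with vapor respectively. Every subsequence has a further subsequence with this property, which proves (a). \qed

\end{document}
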